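\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}

\def\F{{\mathbb F}}
\def\kF{{\overline{\mathbb F}_q}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\eps{{\varepsilon}}
\def\pH{{{}^{\mathrm p}\!H}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Rational points over finite fields:\\ Deterministic decision and counting in singly exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The solvability problem asks whether $s$ polynomials of degree $d$ in $n$ variables have a common zero in $\F_q^n$. Huang and Wong gave a randomized algorithm for this problem, and Kayal a deterministic one, with running time polynomial in $\log q$ but doubly exponential in $n$. We give a deterministic algorithm that decides solvability and approximates the number of solutions in time $(sd)^{O(n^3)}(\log q)^{O(1)}$, over every finite field. Along the way we show that the solutions are covered by absolutely irreducible $\F_q$-subvarieties of the zero set, of total degree at most $\binom{sd}{c}$ in codimension $c$. We also use this bound to show that, over large fields, the lower bound of Doron, Ta-Shma and Tell on hitting sets for polynomials that vanish rarely is tight.
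\end{abstract}

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$. Throughout, $f_1,\ldots,f_s\in\F_q[x_1,\ldots,x_n]$ are nonzero polynomials of degree at most $d$, and $X\subset\A^n$ is their zero set over $\kF$. The {\em solvability problem} is to decide whether $X(\F_q)=X\cap\F_q^n$ is empty. When $q$ is large, the answer is governed by the following subvarieties.

\begin{define}[Stable Components]
A {\em stable component} of $X$ is a maximal member of the family of absolutely irreducible subvarieties of $X$ that are defined over $\F_q$.
\end{define}

Every solution lies on a stable component, and by the Lang--Weil theorem every stable component carries solutions if $q$ is large compared to its degree. Stable components need not be components of $X$. If $a$ is not a square, the only stable component of $x^2=ay^2$ is the origin. In general they can lie deep inside the singular locus.

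Huang and Wong \cite{HW99} gave a randomized algorithm for solvability, and for approximate counting, that runs in polynomial time when $n$ is fixed. Kayal \cite{Kay05} later gave a deterministic algorithm for the decision problem. Both take time $d^{n^{O(n)}}(s\log q)^{O(1)}$. This doubly exponential cost is inherited by their applications, such as the tensor rank algorithms of Bhargava, Saraf and Volkovich \cite{BSV21}.\footnote{The abstract of a lecture by Kayal \cite{KayT} states the running time $\mathrm{poly}(s\cdot d^n\cdot\log p)$ for the decision problem over $\F_p$. We know of no written proof of that bound.} The $p$-adic methods of Lauder and Wan \cite{LW08} and Harvey \cite{Har15} count solutions exactly, but their cost grows like a power of $p$, not of $\log p$. Over the real numbers, in contrast, singly exponential algorithms have been known since the work of Grigoriev and Vorobjov \cite{GV88}.

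Our main result is a singly exponential deterministic algorithm for all finite fields.

\begin{thm}[Solvability and Counting]\label{thm:main}
For $d\ge2$ there is a deterministic algorithm, running in time
\[ (sd)^{O(n^3)}(\log q)^{O(1)}, \]
that outputs an integer $N\ge0$ with $\big||X(\F_q)|-N\big|\le q^{-1/6}N$. In particular, it decides whether $X(\F_q)$ is empty.
\end{thm}

All implied constants are absolute. Under the exponential time hypothesis, time $2^{\Omega(n)}$ is necessary already for $q=2$ and $d=3$. We have not tried to optimize the exponent $n^3$. The algorithm does not output a solution, since no deterministic polynomial time method is known for that task even for the equation $x^2=a$. As an example, whether a three-dimensional tensor over $\F_q$ has rank at most $k$ reduces by linear algebra to $k^3$ cubic equations in $3k^2$ unknowns. It can therefore be decided in time $k^{O(k^6)}$ times a polynomial in the input length.

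The proof uses a bound on stable components that does not depend on $n$ or $q$.

\begin{thm}[Degree Bound]\label{thm:degree}
The degrees of the stable components of $X$ of codimension $c$ in $\A^n$ add up to at most $\binom{sd}{c}$.
\end{thm}

For $c=s$ the bound is at most $(3d)^s$, while a grid of $d^s$ parallel subspaces has total degree $d^s$.

Our last result applies Theorem \ref{thm:degree} to a question about derandomization, which goes back to Goldreich and Wigderson \cite{GW14}.

\begin{define}[Hitting Sets]
A set $S\subseteq\F_q^n$ is {\em $(d,t)$-hitting} if every polynomial of degree at most $d$ that vanishes on at most a $q^{-t}$ fraction of $\F_q^n$ is nonzero at some point of $S$.
\end{define}

Doron, Ta-Shma and Tell \cite{DTT22} proved that such sets have $\log|S|=\Omega((d/t)\log n)$ when $q\le n^{O(1)}$ and $d\le n^{0.49}$. Their upper bound, which is non-explicit and is for $q=2$, is $O((d-t)\log n)$. We close the gap when the field is large, with no restriction to bounded degree.

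\begin{thm}[Hitting Set Bound]\label{thm:hitting}
If $1\le t\le d$ and $q\ge(10d/t)^{6t}$, then $\F_q^n$ contains a $(d,t)$-hitting set with
\[ |S|\le 7d^32^d\binom{n+\lfloor 3d/t\rfloor}{n}. \]
\end{thm}

If also $q\le n^{O(1)}$, then $t=O(\log n)$, and we get $\log|S|=O((d/t)\log n)$. The set is not explicit, and the theorem does not cover small fields such as $\F_2$.

\subsection{Key differences from the algorithms of Huang--Wong and Kayal}

The earlier algorithms replace a component that is not defined over $\F_q$ by its intersection with its conjugates, and then recurse. The degree bound is raised to a power in each of up to $n$ rounds. We avoid this recursion in two ways, depending on the characteristic.

When $p$ is large, we place a hypersurface containing $X$ in a pencil with a smooth one. The linear subspaces tangent to a member of the pencil are the zeros of a discriminant of singly exponential degree. We show that the limit of this discriminant is divisible by the Chow form of every stable component of the matching dimension. Taking the lowest coefficient of a perturbed resultant is an idea of Canny \cite{Can90}. That a limit of dual varieties remembers singular points is classical in characteristic zero, and underlies Pl\"ucker's formulas. What we need is that it remembers all stable components, as soon as $p$ exceeds a singly exponential bound.

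When $p$ is small, we use the trace formula modulo $p$ (see \cite{Wan08}). Counting modulo $p$ does not decide emptiness, so we compute all the moments of $X(\F_q)$ at once, using the basis-tracking technique of Raz and Shpilka \cite{RS05}.

\subsection{Organization}

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to computing the low degree polynomials that vanish on $X(\F_q)$. Sections \ref{sec:small} and \ref{sec:large} do this in small and large characteristic respectively. Section \ref{sec:hitting} proves Theorem \ref{thm:hitting}. Section \ref{sec:degree} proves Theorem \ref{thm:degree}, and depends only on Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We fix the notation
\[ e=sd,\qquad D=e^n. \]

\subsection{Varieties, Chow forms, and point counts}\label{sec:varieties}

Varieties are reduced but may be reducible. The degree of a variety is the sum of the degrees of its components. We use three standard facts about an affine variety of degree $\delta$ and dimension $m$ (see \cite{Hei83,CM06}). It has at most $\delta q^m$ points in $\F_q^n$. It is cut out by polynomials of degree at most $\delta$. The closure of its image under an affine map has degree at most $\delta$.

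Let $\omega_1,\ldots,\omega_s$ be a basis of $\F_{q^s}$ over $\F_q$. The {\em norm polynomial} of the system is
\[ f=\prod_{i=0}^{s-1}\big(\omega_1^{q^i}f_1+\cdots+\omega_s^{q^i}f_s\big). \]
It is a nonzero polynomial over $\F_q$ of degree at most $e$. If $f$ vanishes on an absolutely irreducible $\F_q$-variety, then so does one of the displayed factors, hence all of them, and hence all the $f_i$. Thus $X$ and $V(f)$ have the same stable components and the same $\F_q$-points.

Let $Y\subset\A^n$ have pure dimension $m<n$ and degree $\delta$, and let $\overline Y\subset\PP^n$ be its closure. We identify affine forms on $\A^n$ with linear forms in $x_0,\ldots,x_n$. The {\em Chow form} $\Ch_Y(u_0,\ldots,u_m)$ is a polynomial in the coefficients of $m+1$ such forms, of degree $\delta$ in each form. It vanishes exactly when the forms have a common zero on $\overline Y$. If $Y$ is absolutely irreducible and defined over $\F_q$, then so is $\Ch_Y$. If $u_1,\ldots,u_m$ cut $\overline Y$ in the points $z_1,\ldots,z_\delta$, listed with multiplicity, then up to a nonzero factor independent of $u_0$,
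\begin{equation}\label{eq:chow}
\Ch_Y(u_0,\ldots,u_m)=u_0(z_1)\cdots u_0(z_\delta).
\end{equation}

\begin{lem}[Good Coordinates]\label{lem:coords}
Let $Y$ be as above, and let $U\subset\kF$ have more than $2\delta^2$ elements. There are affine forms $u_0,\ldots,u_m$ with coefficients in $U$ and independent linear parts such that $u_1,\ldots,u_m$ cut $\overline Y$ in exactly $\delta$ distinct points, all in $\A^n$, at which $u_0$ takes distinct values.
\end{lem}
\begin{proof}
Take the resultant in $T$ of $\Ch_Y(u_0-Tx_0,u_1,\ldots,u_m)$ and its derivative, with formal degrees $\delta$ and $\delta-1$. Multiply it by a maximal minor of the matrix of linear parts. By \eqref{eq:chow}, any non-root of this product has the required properties. The product is nonzero by Bertini's theorem, and has degree at most $2\delta^2$ in each variable. So it has a non-root with entries in $U$.
\end{proof}

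For such forms the map $(u_1,\ldots,u_m):Y\to\A^m$ is finite. By B\'ezout's theorem its fibers have at most $\delta$ points, and it is \'etale above $0$.

Cafure and Matera \cite{CM06} proved that, for every $q$, an absolutely irreducible $\F_q$-hypersurface of degree $\delta$ in $\A^{m+1}$ has $q^m$ rational points up to an error of at most $(\delta-1)(\delta-2)q^{m-1/2}+5\delta^{13/3}q^{m-1}$. Their projection argument gives the following.

\begin{lem}[Lang--Weil]\label{lem:LW}
Let $W\subsetneq\A^n$ be an absolutely irreducible $\F_q$-variety of dimension $m$ and degree $\delta$. If $q>2\delta^2$, then
\[ \big||W(\F_q)|-q^m\big|\le\delta^2q^{m-1/2}+6\delta^5q^{m-1}. \]
In particular, $|W(\F_q)|\ge q^m/2$ if $q\ge100\delta^5$.
\end{lem}
\begin{proof}
We may assume $m>0$. Project $W$ to $\A^{m+1}$ by the forms of Lemma \ref{lem:coords}, with $U=\F_q$. The image is an absolutely irreducible hypersurface of degree $\delta$. Its equation is monic of degree $\delta$ in the first variable, with nonzero discriminant $\rho$ of degree at most $\delta^2$. Over $\{\rho\ne0\}$ the projection is a bijection on geometric points, and hence on rational points. Each of the two varieties has at most $\delta^3q^{m-1}$ rational points over $\{\rho=0\}$.
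\end{proof}

It follows that the union of the sets $W(\F_{q^k})$, over any infinite set of integers $k$, is Zariski dense in $W$.

\subsection{The Cartier operator}

Write $\mathbf 1=(1,\ldots,1)$. For a power $Q$ of $p$, let $\kappa_Q$ be the $\F_q$-linear operator on $\F_q[x]$ that sends $x^{Q(\beta+\mathbf1)-\mathbf1}$ to $x^\beta$ and kills all other monomials. We have
\begin{equation}\label{eq:cartier}
\kappa_{QQ'}=\kappa_Q\kappa_{Q'},\qquad \kappa_Q\big(g(x^Q)h\big)=g\,\kappa_Q(h).
\end{equation}
If $\deg_w$ is the total degree in a set $w$ of $c$ of the variables, then
\begin{equation}\label{eq:contract}
\deg_w\kappa_Q(h)\le\big(\deg_wh-c(Q-1)\big)/Q.
\end{equation}
The sum of $z^i$ over $z\in\F_Q$ is $-1$ if $i$ is a positive multiple of $Q-1$, and is $0$ otherwise. For $Q=q^k$ this gives the {\em trace formula}
\begin{equation}\label{eq:trace}
\sum_{z\in\F_Q^n}h(z)=(-1)^n\sum_\beta[x^{(Q-1)(\beta+\mathbf1)}]\,h=(-1)^n\sum_\beta[x^\beta]\,\kappa_Q(hx^\beta),
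\end{equation}
where $[x^\beta]$ extracts a coefficient. In a composition of operators, a polynomial stands for multiplication by that polynomial.

\subsection{Computing with polynomials}

The field $\F_q$ is given by an irreducible polynomial over $\F_p$, and polynomials are stored densely. For polynomials of degree at most $\delta$ in $r$ variables, divisibility and greatest common divisors are linear algebra problems of size $(2\delta)^{O(r)}$. For instance, a least common multiple is a nonzero common multiple of least degree.

We cannot factor deterministically, but we can isolate the absolutely irreducible factors. The ideas in the next lemma are from \cite{Kal85,GKL04,Kay05}. We include a proof to record the dependence on the number of variables.

\begin{lem}[Absolutely Irreducible Factors]\label{lem:factor}
Let $\Delta$ be a squarefree polynomial over $\F_q$ of degree $\delta\ge1$ in $r$ variables, with $q>2\delta^2$. The number and the product of those absolutely irreducible factors of $\Delta$ that are defined over $\F_q$ can be computed deterministically in time $(2\delta)^{O(r)}(\log q)^{O(1)}$.
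\end{lem}
\begin{proof}
As in Lemma \ref{lem:coords}, a search over a grid of side $2\delta^2+1$ finds $a,b\in\F_q^r$ such that $\Delta(a+Tb)$ has $\delta$ distinct roots. After an affine change of variables and scaling, $\Delta(y,T)$ is monic of degree $\delta$ in $T$, and $\chi(T)=\Delta(0,T)$ is separable. Newton iteration over $\F_q[\theta]/(\chi)$ computes the power series root $\alpha(y)$ of $\Delta$ with $\alpha(0)=\theta$, modulo $(y)^{\delta^2+1}$.

For a root $\xi$ of $\chi$, let $\alpha_\xi$ be the specialization of $\alpha$, and let $C_\xi$ be the monic absolutely irreducible factor of $\Delta$ through $(0,\xi)$. For $H\in\kF[y,T]$ of degree at most $\delta$, we have
\begin{equation}\label{eq:test}
C_\xi\mid H\quad\Longleftrightarrow\quad H(y,\alpha_\xi(y))\equiv0\pmod{(y)^{\delta^2+1}}.
\end{equation}
Indeed, the resultant of $C_\xi$ and $H$ has degree at most $\delta^2$, and is a multiple of $H(y,\alpha_\xi)$ in $\kF[[y]]$. So $C_\xi$ is the monic solution of least degree of a linear system.

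Solve this system for all $\xi$ at once, by Gaussian elimination over $\F_q[\theta]/(\chi)$. When a nonzero pivot is not invertible, split the modulus by a gcd and treat the two parts separately. This happens fewer than $\delta$ times. We obtain $\chi=\prod\chi_i$ and polynomials $C^{(i)}$ over $\F_q[\theta]/(\chi_i)$, of degrees $\delta_i$, that specialize to $C_\xi$ at every root $\xi$ of $\chi_i$.

The Frobenius conjugate of $C_\xi$ is $C_{\xi^q}$. Hence $C_\xi$ is defined over $\F_q$ exactly when $\xi$ is a root of one of the polynomials $\chi_i^*=\gcd(\chi_i,C^{(i)}(0,\theta^q))$. The required number is $\sum_i\deg\chi_i^*/\delta_i$. By \eqref{eq:test}, the required product is the nonzero $H$ over $\F_q$ of least degree for which $H(y,\alpha)$ vanishes modulo $\prod\chi_i^*$ and $(y)^{\delta^2+1}$.
\end{proof}

\subsection{Perverse sheaves}

The following facts are used only in Section \ref{sec:limitproof}. Let $\ell\neq p$ be prime and $\Lambda=\F_\ell$. We work with constructible \'etale $\Lambda$-sheaves on varieties over a finite or algebraically closed field of characteristic $p$. We write $\pH^i$ for perverse cohomology. See \cite{BBD82} for (P1) and (P2), and \cite{SGA7} and \cite[Section 4]{Ill94} for (P3).

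\begin{enumerate}
\item[(P1)] Perverse sheaves have finite length. The simple ones are the intermediate extensions of shifted irreducible local systems on smooth connected locally closed subvarieties. Their classes form a basis of the Grothendieck group of constructible complexes. On a smooth variety, the subquotients of a shifted local system are shifted local systems.

\item[(P2)] If $H$ is a hypersurface in a smooth variety, then $\Lambda_H[\dim H]$ is perverse. Extension by zero along an affine open immersion preserves perversity. Up to the shift by the change in dimension, so do smooth pullback and restriction to a geometric generic fiber. If $\pi$ is affine and $\mathcal K$ is perverse, then $\pH^i(R\pi_!\mathcal K)=0$ for $i<0$.

\item[(P3)] Consider varieties over the affine line with coordinate $\eps$. The nearby cycles functor $R\Psi$ at $\eps=0$ commutes with smooth pullback and proper pushforward, and is unchanged by a substitution $\eps=\tau^k$. For a local system on a smooth family, it is the restriction to $\eps=0$. If $\mathcal K$ is perverse, then so are $R\Psi\mathcal K[-1]$ and the shifted vanishing cycles $R\Phi\mathcal K[-1]$.
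\end{enumerate}

\section{The reduction to vanishing polynomials}\label{sec:reduction}

In this section and the next two we assume $d\ge2$, so that $n\le D$. Let $X^*$ be the union of the stable components of $X$. Theorem \ref{thm:degree} gives
\[ \deg X^*\le\sum_{c=1}^n\binom ec\le D. \]
Let $I$ be the space of polynomials over $\F_q$ of degree at most $D$ that vanish on $X(\F_q)$.

\begin{lem}\label{lem:dense}
If $q>100D^6$, then a polynomial $g$ of degree at most $D$ belongs to $I$ if and only if it vanishes on $X^*$.
\end{lem}
\begin{proof}
We have $X(\F_q)\subseteq X^*$. Conversely, if $g$ is not identically zero on a stable component $W$ of dimension $m$, then it has at most $D^2q^{m-1}<q^m/2\le|W(\F_q)|$ rational zeros on $W$.
\end{proof}

We will compute $I$ by two different methods.

\begin{thm}[Small $p$ case]\label{thm:small}
A basis of $I$ can be computed deterministically in time $(pD)^{O(n)}(\log q)^{O(1)}$.
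\end{thm}

\begin{thm}[Large $p$ case]\label{thm:large}
If $p>100D^6$, then a basis of $I$ can be computed deterministically in time $D^{O(n^2)}(\log q)^{O(1)}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $q\le100D^6$, we count the solutions by exhaustive search. Otherwise we compute $I$, using Theorem \ref{thm:small} if $p\le100D^6$ and Theorem \ref{thm:large} if not. If $1\in I$ we output $0$. Suppose now that $1\notin I$, and fix $U\subset\F_q$ of size $2D^2+1$.

For $m=n-1,n-2,\ldots$ we go over all affine maps $\pi:\A^n\to\A^{m+1}$ with coefficients in $U$. For each one we compute the gcd $h_\pi$ of the space
\[ \{h:\deg h\le D,\ h\circ\pi\in I\}, \]
and count its absolutely irreducible factors over $\F_q$ by Lemma \ref{lem:factor}. We stop at the first $m$ for which some count is positive, let $\nu$ be the largest count for this $m$, and output $N=\nu q^m$. The total time is $D^{O(n^2)}(\log q)^{O(1)}$, as required.

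To analyse this, let $m\ge\dim X^*$. The closure of $\pi(X^*)$ is the union of a hypersurface and a variety of codimension at least two, either possibly empty, whose degrees add up to at most $D$. The second variety is cut out by polynomials of at most its own degree, and these have no common factor. By Lemma \ref{lem:dense}, $h_\pi$ is therefore the reduced equation of the hypersurface. Each component of the hypersurface is the closure of the image of an $m$-dimensional stable component. When $\pi$ comes from Lemma \ref{lem:coords}, applied to the union of these stable components, their images are hypersurfaces with disjoint nonempty fibers over $0\in\A^m$, and so are distinct. Thus we stop at $m=\dim X^*$, and $\nu$ is the number of stable components of this dimension.

Lower-dimensional components contribute at most $Dq^{m-1}$ points, and intersections of pairs of components cause an overcount of at most $D^2q^{m-1}$. By Lemma \ref{lem:LW} and the inequality $q>100D^6$,
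\[ \big||X(\F_q)|-\nu q^m\big|\le D^2q^{m-1/2}+7D^5q^{m-1}\le q^{m-1/6}\le q^{-1/6}N.\qedhere \]
\end{proof}

\section{Theorem \ref{thm:small} using the trace formula}\label{sec:small}

Shoup's algorithm \cite{Sho90} constructs $\F_{q^s}$ deterministically in time polynomial in $p$, $s$ and $\log q$. We use it to compute the norm polynomial $f$. The indicator function of $X(\F_q)$ is $1-f^{q-1}$.

For $\alpha\in\{0,\ldots,q-1\}^n$, consider the operators
\[ A_\alpha=\kappa_q\circ x^\alpha f^{q-1},\qquad B_\alpha=\kappa_q\circ x^\alpha. \]
If $\deg g\le D$, then \eqref{eq:trace} gives
\begin{equation}\label{eq:moments}
\sum_{z\in X(\F_q)}g(z)z^\alpha=(-1)^n\sum_{|\beta|\le D+e}[x^\beta]\,(B_\alpha-A_\alpha)(gx^\beta).
\end{equation}
Larger $\beta$ do not contribute, because $\deg(gx^\alpha f^{q-1})\le D+(n+e)(q-1)$. The monomials $z^\alpha$ span all functions on $\F_q^n$. Hence $g\in I$ if and only if \eqref{eq:moments} vanishes for every $\alpha$.

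Let $V$ be the space of polynomials of degree at most $2D+e$. The right side of \eqref{eq:moments} is linear in $g$, and is also linear in the pair $(A_\alpha|_V,B_\alpha|_V)$. So it is enough to find a basis for the span of these $q^n$ pairs.

Write $q=p^a$ and $\alpha=\sum_{i<a}\alpha_ip^i$ with $\alpha_i\in\{0,\ldots,p-1\}^n$. Let $f_{(i)}$ be obtained from $f^{p-1}$ by raising each coefficient to the power $p^i$. Then
\[ x^\alpha f^{q-1}=\prod_{i<a}\big(x^{\alpha_i}f_{(i)}\big)(x^{p^i}), \]
and \eqref{eq:cartier} gives
\[ A_\alpha=T_{a-1,\alpha_{a-1}}\cdots T_{0,\alpha_0},\qquad\text{where }T_{i,\gamma}=\kappa_p\circ x^\gamma f_{(i)}. \]
The operator $B_\alpha$ factors in the same way into the operators $T'_\gamma=\kappa_p\circ x^\gamma$. By \eqref{eq:contract}, all these factors preserve $V$.

Start from the pair of identity operators. At stage $i=0,\ldots,a-1$, multiply each pair in the current list on the left by each of the $p^n$ pairs $(T_{i,\gamma},T'_\gamma)$, and keep only a basis of the span of the products. The list we keep has at most $2(\dim V)^2=D^{O(n)}$ members. After the last stage it is the basis we want. The total time is $(pD)^{O(n)}(\log q)^{O(1)}$. \qed

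\section{Theorem \ref{thm:large} using limit discriminants}\label{sec:large}

Assume $p>100D^6$. Let $F_i$ be the homogenization of $f_i$ to degree $d$, and put
\[ F=F_1\cdots F_s,\qquad G=x_0^e+\cdots+x_n^e. \]
For a form $H$ of degree $e$ in $c$ variables, let $\Disc(H)$ be the resultant of its partial derivatives. It has degree $c(e-1)^{c-1}$ in the coefficients of $H$. Since $p\nmid e$, it is nonzero exactly when $H$ defines a smooth hypersurface in $\PP^{c-1}$. For $c=1$ this hypersurface is empty.

Fix $0\le m<n$, and let $c=n-m$. Let $u=(u_0,\ldots,u_m)$ be linear forms in $x_0,\ldots,x_n$ with indeterminate coefficients. Let $\mu(u)$ be the minor of their coefficient matrix on the columns $x_1,\ldots,x_{m+1}$. Cramer's rule gives an $(n+1)\times c$ matrix $A(u)$, whose entries are zero or signed maximal minors, and whose columns form a basis of the kernel of $u$ when $\mu(u)\ne0$.

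\begin{define}[Limit Discriminant]
The {\em limit discriminant} $\Delta_m(u)$ is the lowest nonzero coefficient in the expansion
\[ \Disc\big((F+\eps G)\circ A(u)\big)=\eps^b\big(\Delta_m(u)+\eps(\cdots)\big). \]
\end{define}

The left side is nonzero, because a general linear section of the smooth hypersurface $V(G)$ is smooth. Its degree is at most $n^2D$ in $u$, and also in $\eps$. We can evaluate it at any point using Canny's method for resultants \cite{Can90}, and so compute $\Delta_m$ by interpolation with $D^{O(n^2)}$ field operations.

\begin{prop}[Limits Detect Stable Components]\label{prop:limit}
If $W$ is a stable component of $X$ of dimension $m$, then $\Ch_W$ divides $\Delta_m$.
\end{prop}

We first deduce Theorem \ref{thm:large}. The polynomial $\Delta_m$ usually has other factors as well, so we have to make sure that they do no harm.

\begin{proof}[Proof of Theorem \ref{thm:large}]
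For each $m$, compute the squarefree part $\Delta$ of $\Delta_m$. Since $p>\deg\Delta_m$, this is $\Delta_m$ divided by its gcd with its partial derivatives. Let $\nabla=(\nabla_0,\ldots,\nabla_n)$ be the gradient of $\Delta$ with respect to the coefficients of $u_0$. Use Lemma \ref{lem:factor} to compute the product $C_m$ of the absolutely irreducible factors over $\F_q$ of
\[ \gcd\big(\Delta,F_1(\nabla),\ldots,F_s(\nabla)\big). \]
For $g$ of degree at most $D$, let $\tilde g=x_0^{D+1}g(x/x_0)$. We claim that
\begin{equation}\label{eq:criterion}
g\text{ vanishes on }X^*\quad\Longleftrightarrow\quad C_m\text{ divides }\tilde g(\nabla)\text{ for every }m.
\end{equation}
The right side is a linear condition on $g$. It involves polynomials of degree $D^{O(1)}$ in at most $n(n+1)$ variables. So the claim and Lemma \ref{lem:dense} prove the theorem.

Suppose $g$ vanishes on $X^*$, and let $C$ be an irreducible factor of $C_m$. If $C$ divides $\nabla_0$, then it divides $\tilde g(\nabla)$, since $x_0$ divides $\tilde g$. Otherwise $(\nabla_1/\nabla_0,\ldots,\nabla_n/\nabla_0)$ is a rational map from $V(C)$ to $X$, defined over $\F_q$. The closure of its image is an absolutely irreducible $\F_q$-subvariety of $X$, and so lies in $X^*$. Again $C$ divides $\tilde g(\nabla)$.

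Conversely, let $W$ be a stable component of dimension $m$. By Proposition \ref{prop:limit}, $\Ch_W$ divides $\Delta$, and it does so exactly once. At a general zero $u$ of $\Ch_W$, exactly one of the factors $u_0(z_i)$ in \eqref{eq:chow} vanishes, and the corresponding point $z$ is a general point of $W$. Differentiating \eqref{eq:chow} shows that $\nabla(u)$ is a nonzero multiple of $z$. Therefore $\Ch_W$ divides every $F_i(\nabla)$, and so divides $C_m$. If it also divides $\tilde g(\nabla)$, then $g(z)=0$, and so $g$ vanishes on $W$. This proves \eqref{eq:criterion}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}\label{sec:limitproof}

By Dirichlet's theorem we can choose the prime $\ell$ to be a primitive root modulo $p$. As in Minkowski's bound for finite linear groups, this ensures that
\begin{equation}\label{eq:tame}
p\nmid|\mathrm{GL}_r(\F_\ell)|\qquad\text{for all }r\le p-2.
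\end{equation}
The prime $\ell$ appears only in the proof, not in the algorithm. Let $H=V(F)\subset\PP^n$. The proof has four parts. We find $W$ among the composition factors of the constant sheaf on $H$, and cut it down to a point. We then show that hyperplanes through this point detect the composition factor, and that they could not do so if $\Ch_W$ failed to divide $\Delta_m$.

\medskip
{\bf a) Finding $W$ in the constant sheaf:} We claim that $\overline W$ is the support of a composition factor of the perverse sheaf $\Lambda_H[n-1]$ over $\F_q$.

For nonempty $J\subseteq\{1,\ldots,s\}$, let $H_J=\bigcup_{i\in J}V(F_i)$. The open set $H\setminus H_J$ is affine. By (P2), its extension by zero gives a short exact sequence of perverse sheaves in which $\Lambda_{H_J}[n-1]$ is a quotient of $\Lambda_H[n-1]$. Let $\tilde X=V(F_1,\ldots,F_s)$. Inclusion--exclusion in the Grothendieck group gives
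\[ [\Lambda_{\tilde X}]=\sum_{J\ne\emptyset}(-1)^{|J|+1}[\Lambda_{H_J}]. \]
Expand this class in the basis of simple perverse sheaves. Each $\mathcal S$ with nonzero coefficient is supported in $\tilde X$, by the left side, and is a composition factor of $\Lambda_H[n-1]$, by the right side.

The support of such an $\mathcal S$ is irreducible over $\F_q$. Suppose it has $r>1$ geometric components. Over $\kF$, the sheaf $\mathcal S$ is then a direct sum of $r$ intermediate extensions, which Frobenius permutes cyclically. So its trace at a point over $\F_{q^k}$ is zero unless $r$ divides $k$. On the other hand, $\Lambda_{\tilde X}$ has trace $1$ at every point of $W(\F_{q^k})$. Hence, for all large primes $k$, these points lie in those supports that are absolutely irreducible. By density, $W$ lies in one such support. By maximality of $W$, that support is $\overline W$.

\medskip
{\bf b) Cutting down to a point:} Let $\Omega$ be an algebraic closure of the field generated over $\F_q$ by the coefficients of $u_1,\ldots,u_m$. Let $\Pi\cong\PP^c_\Omega$ be the zero set of these forms. The variety of tuples $(x,u_1,\ldots,u_m)$ with all $u_i(x)=0$ is smooth over $\PP^n$, and $\Pi$ is its geometric generic fiber over the space of forms. By (P2), restriction to $\Pi$ followed by the shift $[-m]$ is exact on perverse sheaves. So $\Lambda_{H\cap\Pi}[c-1]$ has a nonzero subquotient supported on the finite set $\overline W\cap\Pi$. It therefore has a skyscraper sheaf $\Lambda_z$ as a composition factor, for some $z\in\overline W\cap\Pi$.

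Let $\mathcal X=V(F+\eps G)\subset\Pi\times\A^1$, and let $\mathcal N=R\Psi\Lambda_{\mathcal X}[c-1]$. By (P2) and (P3), all three terms of the triangle
\[ \Lambda_{H\cap\Pi}[c-1]\longrightarrow\mathcal N\longrightarrow R\Phi\Lambda_{\mathcal X}[c-1] \]
are perverse. It is thus a short exact sequence, and $\Lambda_z$ is a composition factor of $\mathcal N$.

\medskip
{\bf c) Passing to hyperplanes:} Let $\Pi^\vee$ be the space of hyperplanes in $\Pi$. Let $\pi_1,\pi_2$ be the projections from the incidence variety in $\Pi\times\Pi^\vee$. The Radon transform is
\[ \mathcal R(\mathcal K)=R\pi_{2*}\pi_1^*\mathcal K[c-1]. \]
We recall from Brylinski \cite{Bry86} that $\pH^i\mathcal R(\mathcal K)$ is constant for perverse $\mathcal K$ and $i\ne0$. Indeed, the complement of the incidence variety is affine over $\Pi^\vee$. By (P2), for $i<0$ the sheaf $\pH^i\mathcal R(\mathcal K)$ is therefore a quotient of a perverse cohomology sheaf of the constant complex with fiber $R\Gamma(\Pi,\mathcal K)$. The case $i>0$ follows by duality.

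So $\pH^0\mathcal R$ is exact up to constant sheaves. Now $\mathcal R(\Lambda_z)=\Lambda_{z^\vee}[c-1]$, where $z^\vee$ is the set of hyperplanes through $z$. This sheaf is simple and not constant, so it is a composition factor of $\pH^0\mathcal R(\mathcal N)$. By (P1) we conclude:
\begin{equation}\label{eq:singular}
\text{$\mathcal R(\mathcal N)$ does not have locally constant cohomology near any point of $z^\vee$.}
\end{equation}

\medskip
{\bf d) Tameness:} Suppose that $\Ch_W$ does not divide $\Delta_m$. It does not divide $\mu$ either, since $\mu$ is the Chow form of a linear space at infinity. By Gauss's lemma, $\Ch_W$ and $\mu\Delta_m$ are coprime as polynomials in $u_0$ over $\Omega$. The linear form $u_0(z)$ divides $\Ch_W$, so there is a choice of $u_0$ over $\Omega$ with $u_0(z)=0$ and $\mu\Delta_m\neq0$. Let $h\in z^\vee$ be the hyperplane it defines.

Let $\rho:\mathcal Y\to\Pi^\vee\times\A^1$ be the family of hyperplane sections of the fibers of $\mathcal X$. By the definition of $\Delta_m$, there is an open neighborhood $O$ of $(h,0)$ such that $\rho$ is smooth and proper over $O^\circ=O\setminus\{\eps=0\}$. The fibers over $O^\circ$ are smooth hypersurfaces of degree $e$ in $\PP^{c-1}$. Their $\F_\ell$-Betti numbers are the same as over the complex numbers, and are at most $e^c\le p-2$.

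By \eqref{eq:tame}, the local systems $R^i\rho_*\Lambda$ on $O^\circ$ have monodromy groups of order prime to $p$. By Abhyankar's lemma and purity of the branch locus, after a substitution $\eps=\tau^k$ they extend to local systems across $\tau=0$. By (P3), the complex $R\Psi(R\rho_*\Lambda)$ has locally constant cohomology near $h$. But (P3) also shows that this complex is a shift of $\mathcal R(\mathcal N)$. This contradicts \eqref{eq:singular}. \qed

\section{Hitting Set Bound}\label{sec:hitting}

In this section we prove Theorem \ref{thm:hitting}. There are too many polynomials for a direct union bound. We show instead that their zero sets fit inside a small number of sparse sets.

Let $1\le c\le\min(d,n)$, and let $Y\subset\A^n$ be an $\F_q$-variety of pure codimension $c$ and degree $\delta\le\binom dc$. Put $j=\lceil3d/c\rceil$. Since $c!\ge2(c/3)^c$, we have
\begin{equation}\label{eq:j}
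j^c\ge2\delta,\qquad c(j-1)\le3d.
\end{equation}
The hypothesis of Theorem \ref{thm:hitting} implies $q\ge(10d)^6$, so the field $E=\F_{q^d}$ has more than $2\delta^2$ elements. By Lemma \ref{lem:coords}, there are affine coordinates $(y,w)\in\A^{n-c}\times\A^c$ over $E$ such that the closures of $Y$ and $L=\{y=0\}$ meet transversally in $\delta$ points, all affine. At these points $Y$ is the graph of power series $w=\varphi_i(y)$, for $i=1,\ldots,\delta$. Let $\bar\varphi_i$ consist of the terms of $\varphi_i$ of degree less than $j$.

\begin{define}[Types]
A {\em type} of $Y$ consists of such a coordinate system together with the set $\{\bar\varphi_1,\ldots,\bar\varphi_\delta\}$.
\end{define}

The next proof uses the method of multiplicities \cite{DKSS13}, with weights.

\begin{lem}[Containers]\label{lem:container}
The union of all varieties with a given type contains at most a $10d^3/q$ fraction of $\F_q^n$.
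\end{lem}
\begin{proof}
Let $M=10d^3$. The sum of the Galois conjugates of the direction space of $L$ is defined over $\F_q$, and has dimension at most $cd$. Its translates by vectors of $\F_q^n$ partition $\F_q^n$. Fix one such translate $B$. By the Schwartz--Zippel lemma, it is enough to find a nonzero polynomial on $B$ of degree at most $M$ that vanishes on $Y\cap B$ for every $Y$ of the given type.

Let $B'$ be the affine span of $B$ and $L$. It has dimension $a\le cd+1\le2d^2$, and is the product of a linear subspace of $y$-space with $\A^c$. We look for a nonzero polynomial $P$ on $B'$, over $\kF$ and of degree at most $M$, such that for each $i$ the polynomial
\[ P\big(y,\bar\varphi_i(y)+v\big)\quad\text{has no monomial }y^\alpha v^\beta\text{ with }|\alpha|+j|\beta|\le M. \]
The map $(\alpha,\beta,\gamma)\mapsto(\alpha,j\beta+\gamma)$ is injective for $\gamma\in\{0,\ldots,j-1\}^c$. By \eqref{eq:j}, the number of linear conditions on $P$ is therefore at most
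\[ \frac{\delta}{j^c}\binom{M+3d+a}{a}\le\frac12\Big(1+\frac{3d}{M}\Big)^a\binom{M+a}{a}<\binom{M+a}{a}. \]
So $P$ exists.

Let $Y$ have the given type, and let $z=(y^*,w^*)\in Y\cap B$. If $y^*=0$, then $z$ is one of the $\delta$ base points, and $P(z)=0$. Otherwise let $L'$ be the affine span of $L$ and $z$, and let $C$ be a component of $Y\cap L'$ through $z$. We have $\dim C\ge1$, and $\overline C$ meets the hyperplane $\overline L$ of $\overline{L'}$ only at base points. At a base point, $Y\cap L'$ is the smooth branch $\tau\mapsto(\tau y^*,\varphi_i(\tau y^*))$. So $C$ is a curve through exactly $\deg C$ base points. At each of them $v=\varphi_i-\bar\varphi_i$ has order at least $j$ in $\tau$, so $P$ has order more than $M$. By B\'ezout's theorem, $P$ vanishes on $C$.

If $B=B'$ we are done. Otherwise $B$ is a hyperplane of $B'$ disjoint from $L$. Divide $P$ by the highest possible power of the equation of $B$. Each curve $C$ above meets $L$, so it is not contained in $B$, and the quotient still vanishes on it. The restriction of the quotient to $B$ is the polynomial we want.
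\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
Let $f$ have degree at most $d$ and at most $q^{n-t}$ zeros. Apply Theorem \ref{thm:degree} with $s=1$. A stable component of $V(f)$ of codimension $c<t$ would have degree $\delta\le\binom dc\le(3d/t)^t$, so that $q\ge100\delta^5$. By Lemma \ref{lem:LW} it would have at least $q^{n-c}/2>q^{n-t}$ points, which is impossible. So the zeros of $f$ lie in $Y_t\cup\cdots\cup Y_d$, where $Y_c$ is an $\F_q$-variety that is empty or has pure codimension $c$ and degree at most $\binom dc$.

We count the types for a fixed $c\ge t$, treating the empty variety as a type with $\delta=0$. Let $\Gamma=\binom{n+\lfloor3d/t\rfloor}{n}$. There are at most $2^d$ choices of $\delta$, and at most $|E|^{n(n+1)}$ coordinate systems. The truncations form a Galois-stable set of $\delta$ points in an affine space over $E$ of dimension $r\le d\Gamma$. The zeta function of this space is $1/(1-|E|^rT)$, so there are at most $|E|^{r\delta}$ such sets. Altogether there are at most $q^{2d^22^d\Gamma}$ types.

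Taking one type for each $c$ and applying Lemma \ref{lem:container}, we obtain at most $q^{K}$ subsets of $\F_q^n$, where $K=2d^32^d\Gamma$. Each has density at most $10d^4/q\le q^{-1/3}$, and the zero set of every $f$ as above lies in one of them. The probability that $3K+1$ independent uniform points all lie in one of these subsets is at most $q^Kq^{-(3K+1)/3}<1$. So some choice of these points is $(d,t)$-hitting.
\end{proof}

\section{Proof of Theorem \ref{thm:degree}}\label{sec:degree}

By Section \ref{sec:varieties} we may assume that $X=V(f)$, where $f\neq0$ has degree at most $e$. We use the contraction property of Cartier operators as in Anderson \cite{And00}, and a filtration of the kind studied by Blickle and B\"ockle \cite{BB11}. A binomial bound of a similar shape for compatibly Frobenius split subvarieties was proved by Schwede and Tucker \cite{ST10}. We do not assume any splitting.

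Let $R=\F_q[x]$ and $\phi=\kappa_q\circ f^{q-1}$. By \eqref{eq:cartier}, for $Q=q^k$ and $g\in R$ we have
\[ \phi^k=\kappa_Q\circ f^{Q-1},\qquad g\circ\phi^k=\phi^k\circ g^Q, \]
and consequently
\begin{equation}\label{eq:power}
(\phi^k\circ g)^i=\phi^{ki}\circ g^{1+Q+\cdots+Q^{i-1}}.
\end{equation}
By \eqref{eq:contract}, the operator $\phi^k\circ g$ lowers all sufficiently large degrees. So it has a finite-dimensional invariant subspace that every orbit eventually enters. We define its trace to be the trace on any such subspace. This does not depend on the choice, makes sense on invariant subquotients, and is additive in exact sequences. Since $\phi^k(gfh)=f\kappa_Q(gh)$, the ideal $(f)$ is invariant. Applying \eqref{eq:trace} to $R$ and to $(f)$ gives
\begin{equation}\label{eq:traceX}
\tr\big(\phi^k\circ g\mid R/(f)\big)=(-1)^{n+1}\sum_{z\in X(\F_{q^k})}g(z).
\end{equation}

A {\em piece} is a module $J/J'$, where $(f)\subseteq J'\subseteq J$ are $\phi$-invariant ideals. A piece is {\em null} if there is an $r\geq1$ such that $\phi^k\circ g$ has trace zero on it for all $g$ and all $k$ coprime to $r$. A piece is {\em essential} if it has a single associated prime, its support is absolutely irreducible, and $\phi$ is not nilpotent on it.

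\begin{lem}\label{lem:filter}
Every piece has a finite filtration whose quotients are null or essential pieces.
\end{lem}
\begin{proof}
We use Noetherian induction on the support. Let $M\ne0$ be a piece, and let $\mathfrak p$ be a minimal prime of its support. The kernel of $M\to M_{\mathfrak p}$ is $\phi$-invariant, because $g\phi(v)=\phi(g^qv)$. It has smaller support than $M$. Dividing by it, we may assume that $\mathfrak p$ is the only associated prime of $M$.

If $\phi$ is nilpotent on $M$, then $M$ is null by \eqref{eq:power}. If it is not, and $V(\mathfrak p)$ is absolutely irreducible, then $M$ is essential.

It remains to treat the case where $V(\mathfrak p)$ has $r>1$ geometric components. Their ideals $\mathfrak p_1,\ldots,\mathfrak p_r$ are the associated primes of $M\otimes\F_{q^r}$. Let $M_i\subseteq M\otimes\F_{q^r}$ be the submodule of elements killed by a power of $\mathfrak p_i$. The sum of the $M_i$ is direct, since there are no other associated primes. It is Galois-stable, so it equals $M'\otimes\F_{q^r}$ for a submodule $M'$ of $M$. The quotient $M/M'$ has smaller support than $M$.

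Extend $\phi$ linearly over $\F_{q^r}$. The identity $g(x)\phi(v)=\phi(g(x^q)v)$ shows that $\phi$ maps $M_i$ into the summand for the Frobenius conjugate of $\mathfrak p_i$. In particular $M'$ is $\phi$-invariant. For $k$ coprime to $r$, the operator $\phi^k\circ g$ moves the summands by a permutation without fixed points. We may compute its trace on a subspace that is the direct sum of its projections to the $M_i$, and so the trace is zero. Thus $M'$ is null, and induction applies to $M/M'$.
\end{proof}

\begin{lem}\label{lem:cover}
Filter $R/(f)$ as in Lemma \ref{lem:filter}. Every stable component of $X$ is the support of an essential quotient. Moreover, for infinitely many $k$, the stable components of $X$ over $\F_{q^k}$ are the same as over $\F_q$.
\end{lem}
\begin{proof}
Let $W_1,\ldots,W_b\subseteq X$ be the supports of the essential quotients. Let $r$ be the product of the integers attached to the null quotients. Suppose that $k$ is coprime to $r$, and that $g\in R$ vanishes on all the $W_i$. For every $h\in R$, the operator $\phi^k\circ gh$ is nilpotent on each essential quotient, by \eqref{eq:power}. Hence \eqref{eq:traceX} gives
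\[ \sum_{z\in X(\F_{q^k})}g(z)h(z)=0. \]
By linearity this holds for all $h\in\F_{q^k}[x]$, so $g$ vanishes on $X(\F_{q^k})$. We have shown that $X(\F_{q^k})\subseteq\bigcup W_i$ for every $k$ coprime to $r$.

Now let $W\subseteq X$ be absolutely irreducible and defined over $\F_{q^k}$, for such a $k$. Its points over the fields $\F_{q^{kk'}}$ with $k'$ coprime to $r$ are dense, so $W$ lies in some $W_i$. Therefore the stable components over $\F_{q^k}$ are exactly the maximal $W_i$. This includes the case $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
By Lemma \ref{lem:cover}, there are finitely many stable components, and we may assume that $q$ is as large as we like. Apply Lemma \ref{lem:coords} to the union of those of codimension $c$. We obtain coordinates $(y,w)\in\A^{n-c}\times\A^c$ over $\F_q$ in which the function field of each such component $W$ has degree $\deg W$ over $K=\F_q(y)$. Define $\phi$ and choose the filtration in these coordinates. Extend $\phi$ to $K[w]$ by setting $\phi(h/b)=\phi(hb^{q-1})/b$ for nonzero $b\in\F_q[y]$. We use a subscript $K$ for the corresponding localization.

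Let $V\subset K[w]$ be the space of polynomials of degree at most $e-c$, so that $\dim_KV=\binom ec$. Let $M=J/J'$ be an essential quotient supported on $W$. The space $M_K$ contains $M$, and is finite-dimensional over $K$. For every $i$, the image $\phi^i(M_K)$ is a nonzero $K[w]$-submodule. Its composition factors are copies of the function field of $W$, so its dimension over $K$ is at least $\deg W$.

Since $M_K$ is finite-dimensional, all its elements have representatives in $J_K$ of uniformly bounded degree in $w$. By \eqref{eq:contract},
\[ \deg_w\phi(h)-(e-c)\le\frac{\deg_wh-(e-c)}{q}. \]
So for large $i$, every element of $\phi^i(M_K)$ has a representative in $J_K\cap V$. It follows that
\[ \dim_K(J_K\cap V)-\dim_K(J'_K\cap V)\ge\deg W. \]
Distinct stable components occur at distinct steps of the filtration. Adding these inequalities gives $\sum_W\deg W\le\dim_KV=\binom ec$.
\end{proof}

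\end{document}
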